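\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{definition}[1][Definition:]{\begin{trivlist}
\item[\hskip \labelsep {\it #1}]}{\end{trivlist}}
\newenvironment{example}[1][Example:]{\begin{trivlist}
\item[\hskip \labelsep {\it #1}]}{\end{trivlist}}

\newcommand{\vc}{\circledast}
\newcommand{\cc}{\boxtimes}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\hy}{\hat{\mathsf{y}}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}
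\newcommand{\sY}{\mathsf{Y}}
\newcommand{\hY}{\hat{\mathsf{Y}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{Polynomial Gap to Capacity for LDPC Codes\\ by Multiscale Spatial Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that low-density parity-check codes with message-passing decoding approach the capacity of general binary memoryless symmetric (BMS) channels at a block length polynomial in the inverse gap. For each $C\in(0,1)$ there is a constant $\mu$ such that, for all $N\ge\eps^{-\mu}$, some code of length $N$ and rate at least $C-\eps$ has block error probability $\exp(-N^{\Omega(1)})$ on every BMS channel of capacity at least $C$. Its parity-check matrix has $O(\log(1/\eps))$ ones in each row and column, which is the optimal order, and no bit is punctured. The decoder applies the sum-product rules on the Tanner graph, with a fixed schedule and decision feedback. The codes are spatially coupled on $O(\log(1/\eps))$ different length scales. A conservation law determines the entropies along the decoding profile, and a contraction estimate shows that computation trees of polynomial size suffice to reach this profile.
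\end{abstract}

\section{Introduction}

Low-density parity-check (LDPC) codes \cite{Gal} that are spatially coupled \cite{FZ} achieve the capacity of all binary memoryless symmetric (BMS) channels under belief propagation (BP) \cite{KRU13}, \cite{KYMP}. The mechanism is well understood at the level of density evolution (DE): a decoding front crosses the code, driven by a potential \cite{KRU15}. For scalar systems in the continuum, El-Khatib, Macris, Richardson and Urbanke \cite{EMRU} used displacement convexity to identify the front at threshold as the minimizer of this potential, unique up to translation among monotonic profiles.

All these results concern the limit of infinite length. To communicate within $\eps$ of capacity at a reasonable cost one also needs the length to be polynomial in $1/\eps$. This property is called \emph{polynomial gap to capacity}, or a finite scaling exponent. It holds for polar codes \cite{Ari}, as shown in \cite{GX}, \cite{HAU}, and variants of polar codes have exponents close to the optimal value $2$ \cite{GRY}. Guruswami and Xia \cite{GX} pointed out that no rigorous bound of this kind was available for spatially coupled codes. On the binary erasure channel (BEC) there are the codes of \cite{LMSS} and the scaling laws of \cite{OU}, and a heuristic argument suggests the exponent $3$ for coupled codes \cite{MHU}, \cite{FHMV}. Recent capacity theorems for general channels, such as \cite{Kas}, still send the section size to infinity first. To our knowledge, no LDPC codes with check weights of order $\log(1/\eps)$ were known to have polynomial gap to capacity under efficient decoding, even on the binary symmetric channel (BSC).

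The obstacle is that the front slows down near threshold \cite{AST}, so that the number of iterations grows like a power of $1/\eps$. The usual justification of DE needs a computation tree without repeated nodes, and therefore a length exponential in the number of iterations. In this paper we build coupled codes for which trees of polynomial size are enough.

\begin{theorem}\label{thm:main}
For every $C\in(0,1)$ there are constants $\mu,\delta>0$ such that, for every $\eps\in(0,\frac12]$ and every integer $N\ge\eps^{-\mu}$, there is a binary parity-check matrix with $N$ columns and the following properties.
\begin{enumerate}
\item The code has rate at least $C-\eps$. Each row and each column has at most $\mu\log_2(1/\eps)$ ones.
\item On every BMS channel of capacity at least $C$, the sum-product decoder with decision feedback of Section~\ref{sec:decoder} has block error probability at most $\exp(-N^\delta)$.
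\item The decoder performs $O(N(\eps^{-\mu}+\log N))$ operations on messages. Its schedule depends neither on the channel nor on the received word.
\end{enumerate}
\end{theorem}

Here and below, implied constants depend only on $C$. A parity-check density of order $\log(1/\eps)$ is necessary even under optimal decoding \cite{Gal}, \cite{SU}. The theorem concerns a new ensemble and a particular schedule. It does not give the scaling of the usual regular coupled ensemble under flooding BP, and our exponent $\mu$ is very large.

The proof rests on three propositions. Proposition~\ref{prop:cons} is a conservation law for a fixed point of the continuum DE equations. Proposition~\ref{prop:shape} deduces the shape of this fixed point from the entropy of the channel alone. Proposition~\ref{prop:conv} shows that the decoder comes close to the fixed point in time $O(\log(1/\eps))$.

Several ingredients are borrowed. The continuum point of view is that of \cite{KRU15}, \cite{EMRU}, and the conservation law is a relative of the spatial integration of \cite{KRU15} and of the area theorem \cite{RU}. A cascade of classes of geometrically decreasing size appears in \cite{LMSS}. Successive decisions, with bad positions frozen, are modeled on \cite{Ari} and on windowed decoding \cite{ISUW}. The last decoding stage uses the doubly exponential convergence of \cite{Gal}, \cite{LTZC}, and the reduction to finitely many channels follows \cite{KRU13}.

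Section~\ref{sec:setup} describes the codes and the decoder. Sections~\ref{sec:cons}, \ref{sec:shape} and \ref{sec:conv} prove the three propositions. Section~\ref{sec:finite} passes to finite graphs and proves the theorem, and Section~\ref{sec:ill} gives two applications. Technical lemmas are proved in the appendix.

\section{Set Up and Construction}\label{sec:setup}

\subsection{Densities}

We identify a BMS channel with the density of its log-likelihood ratio (LLR). The variable and check node convolutions are $\vc$ and $\cc$, and the useless and perfect channels are $\Delta_0$ and $\Delta_\infty$. We write $\sa'\preceq\sa$ if $\sa'$ is degraded with respect to $\sa$. Let $H$ be the entropy, $I=1-H$ the capacity, $B$ the Bhattacharyya parameter, and $Q$ the mean of $\tanh^2(\mathrm{LLR}/2)$. Both convolutions preserve $\preceq$. Degradation increases $H$ and $B$ and decreases $Q$. We use the standard relations \cite[Ch.~4]{RU}, \cite{KYMP}
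\begin{gather}
H(\sa\vc\sy)+H(\sa\cc\sy)=H(\sa)+H(\sy),\label{eq:dual}\\
B(\sa\vc\sy)=B(\sa)B(\sy),\qquad Q(\sa\cc\sy)=Q(\sa)Q(\sy),\qquad B(\sa\cc\sy)\le B(\sa)+B(\sy),\label{eq:mult}\\
1-Q\le H\le B\le\sqrt{1-Q}.\label{eq:order}
\end{gather}
In particular $I\le Q$, $H^2\le 1-Q$ and $B\le\sqrt H$. For $\sa'\preceq\sa$ we put $d(\sa',\sa)=B(\sa')-B(\sa)\ge0$.

\begin{lemma}\label{lem:contract}
If $\sa'\preceq\sa$, then $d(\sa'\cc\sy,\sa\cc\sy)\le Q(\sy)\,d(\sa',\sa)$ for every $\sy$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:basic}.
\end{IEEEproof}

\subsection{The ensemble}

Let $h_0=1-C$. We first fix constants that depend only on $C$. Choose a multiple $r$ of $3$ such that $\gamma=3/r\le h_0^4/3200$, and set
\[
\sigma=\frac1{24r},\quad \eta=\frac{\sigma^2}2,\quad \kappa=\frac{\eta^2}4,\quad \lambda=\frac\kappa4,\quad \omega=1+\frac{18}\lambda,\quad m=\Big\lceil\frac{100}{\kappa^2}\Big\rceil,\quad M=m+1 .
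\]
Then choose $R$ and an integer $K$ so large that
\begin{equation}\label{eq:RK}
R\ge \frac{108M\omega^M}{\kappa},\qquad 2R^{-1/2}+10e^{-\kappa\sqrt R/2}\le\eta,\qquad \omega^Me^{-\lambda K}\le\frac\eta4 .
\end{equation}
We will obtain the rate $C-45\eps$ and rescale $\eps$ at the end, so we assume $\eps\le\min(C,1/90)$. Put
\[
h=h_0+\eps,\qquad J=\lceil\log_2(1/\eps)\rceil,\qquad k=KJ,\qquad L=k/\eps,\qquad n=(1-\eps)N/L .
\]
Gallager \cite[App.~C]{Gal} showed that there is a constant $K_1=K_1(r)$ such that, for each $g\ge1$, some $(3,r)$-regular Tanner graph $\Gamma$ has girth greater than $4g+4$ and $b\le K_1^g$ bits. It has $\gamma b$ checks. We take $g=\lfloor\log N/(8\log K_1)\rfloor$. Then $b\le N^{1/8}$, and $g>k$ if $N\ge\eps^{-\mu}$ with $\mu$ large.

Each bit will have a \emph{class} $j\in\{1,\dots,J+1\}$ and each check a \emph{level} $s\in\{1,\dots,JM\}$. Level $s$ has length scale $\Lambda_s=R^{-s}$ and is coupled to class $j(s)=\lfloor s/M\rfloor+1$. Let $\cS_j=\{s:j(s)=j\}$. A level is \emph{free} if it is not a multiple of $M$. We write $\cS_j^\circ$ for the set of free levels in $\cS_j$. It has $m$ elements if $j\le J$ and is empty if $j=J+1$. Define
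\begin{equation}\label{eq:alpha}
\alpha_1=\frac{h-\eta}{m},\qquad \alpha_j=\frac{h-\eta-2(\gamma-\eta)}{m}\quad(2\le j\le J).
\end{equation}

\begin{definition}
The \emph{multiscale graph} is made of \emph{units}, placed on $[0,L+k]$ by independent Poisson processes.
\begin{itemize}
\item \emph{Cells} of class $j$ have intensity $2^{-j}n/b$. For $j\le J$, a cell is a copy of $\Gamma$ whose bits have class $j$ and whose checks have level $jM$. A cell of class $J+1$ consists of $b$ bits and no checks.
\item For each free level $s$, single checks of level $s$ have intensity $\alpha_{j(s)}2^{-j(s)}n$.
\end{itemize}
Consider a unit at position $p$ with $q$ checks of level $s$, and a cell of class $j(s)$ with position in $(p-k\Lambda_s,p)$. Independently for all such pairs, with probability $qb2^{j(s)}/(n\Lambda_s)$, we add one \emph{coupling edge} from a uniform check of the unit to a uniform bit of the cell.
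\end{definition}

These probabilities are at most $\bar\varphi=b^22^{J+1}R^{JM}/n$, which is less than $1$ for $\mu$ large. Along coupling edges, a check of level $s$ sees bits to its left with intensity $1/\Lambda_s$. A bit of class $j(s)$ sees checks of level $s$ to its right with intensity $\beta_s/\Lambda_s$. Here $\beta_s$ and a companion constant $\kappa_s\in[\kappa,\frac14]$ are given by
\[
(\beta_s,\kappa_s)=\begin{cases}(\alpha_{j(s)},\,\kappa)& s\text{ free},\\ (2\gamma,\,h_0^2/4)&\text{otherwise}.\end{cases}
\]
Our choice of constants gives
\begin{equation}\label{eq:load}
\beta_s\le\frac{\kappa_s^2}{100},\qquad m\alpha_j\le1,\qquad \sum_{s\in\cS_j}\beta_s\le2 .
\end{equation}
Every check requires the sum of all its neighbors to be zero. The code is obtained by shortening a small set of bits, specified in Section~\ref{sec:finite}. These bits are fixed to zero and are not transmitted.

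\subsection{The decoder}\label{sec:decoder}

The cells are decided from left to right. Call the current cell the \emph{root} and measure positions from it. Bits at negative positions have been decided, and their values are substituted into their checks. In particular, the checks of the root have no undecided neighbor outside the root. A check of level $s$ at position $p$ is given the \emph{delay}
\[
\tau_s(p)=1+p/\Lambda_s .
\]

\begin{definition}
For a bit $i$ of the root, the \emph{tree} $\cT_i$ consists of the non-backtracking walks that leave $i$ by a coupling edge, avoid negative positions, and visit checks of total delay at most $k$.
\end{definition}

Thus $\cT_i$ is the computation tree of BP, started afresh and run for time $k$, when each check responds after its delay. The decoder computes the LLR of each bit $i$ of the root by the sum-product rules on $\cT_i$. It uses these LLRs as inputs to $g$ iterations of BP on the root's copy of $\Gamma$, and decides by sign. Shortened bits have LLR $+\infty$, which is the same as deleting them.

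\begin{lemma}\label{lem:cell}
Suppose that the parities of the checks of $\Gamma$ are known, and that its bits are observed independently through a channel with $B\le2\sigma$. After $g$ iterations of BP, the LLR of each bit has Bhattacharyya parameter at most $2^{-2^g}$.
\end{lemma}
\begin{IEEEproof}
By the girth assumption, DE is exact. By \eqref{eq:mult}, the parameters $B_\ell$ of the bit-to-check messages satisfy $B_0\le 2\sigma$ and $B_{\ell+1}\le2\sigma(rB_\ell)^2$. Since $2\sigma r\le\frac12$, induction gives $rB_\ell\le2^{-2^\ell}$.
\end{IEEEproof}

\subsection{Discussion}

The following example and remarks explain the design. They are not used in the proofs.

\begin{example}
Take the BEC$(h)$, one class of bits, and a single free level with $\alpha<h$ checks per bit and scale $\Lambda$. Let $x(u)$ be the erasure probability of a bit at distance $u$ from the root, and let $q(u)$ be the probability that a check there sends a non-erased message. The DE equations give $\Lambda x'=\alpha xq$ and $\Lambda q'=-xq$. Hence $x+\alpha q$ is constant. Since $q(0)=1$ and $q(\infty)=0$, we find $x(0)=h-\alpha$. Each check removes exactly one bit of entropy.
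\end{example}

A level with small $\alpha$ is far from critical, so its messages converge quickly. Separating the scales preserves this property when many levels are superposed. Still, free levels alone cannot finish the decoding: at entropy $x$, checks with about $1/x$ undecided neighbors matter, and the trees become too large. We therefore stop at the constant entropy $\eta$ and let the checks of the cell do the rest.

These checks spend $\gamma$ per bit to remove only $\eta$. The excess $\gamma-\eta$ is recovered through their coupling edges, as information about the next class. That class is half as large, which explains the term $2(\gamma-\eta)$ in \eqref{eq:alpha}. After $J$ classes only a fraction $O(\eps)$ of the bits is left, and we can afford to shorten them.

\section{The Conservation Law}\label{sec:cons}

In this section and the next two we fix a channel $\ch$ with $H(\ch)=h$, and no bit is shortened. We first study a reference system in which inference inside each cell is exact. It serves only for the analysis.

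Let $U$ be uniform on $\{0,1\}^b$. Observe each bit of $U$ through a channel $\sa$, and each of its $\gamma b$ parities in $\Gamma$ through a channel $\sz$. Let $\sx_\Gamma(\sa,\sz)$ be the LLR density of a uniformly chosen bit given all observations. Let $\se_\Gamma(\sa,\sz)$ be that of a uniformly chosen parity given all observations except its own. Let $G(\sa,\sz)$ be the conditional entropy of $U$ divided by $b$. Each parity observation carries at most $I(\sz)$ bits, and entropy is subadditive, so
\begin{equation}\label{eq:G}
H(\sa)-\gamma I(\sz)\le G(\sa,\sz)\le H(\sx_\Gamma(\sa,\sz)).
\end{equation}

For a family of densities $\sx(v)$, let $\cP_\cc(\sx;\rho;u,u')$ be the average of $\sx(v_1)\cc\sx(v_2)\cc\cdots$ over a Poisson process $\{v_i\}$ of intensity $\rho$ on $(u,u')$. Define $\cP_\vc$ in the same way. The empty products are $\Delta_\infty$ and $\Delta_0$, respectively. The reference DE equations on $[0,k]$ are
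\begin{equation}\label{eq:DE}
\sy_s(p)=\cP_\cc(\sx_{j(s)};\Lambda_s^{-1};0,p),\qquad
\sa_j(u)=\ch\vc\mathop{\vc}_{s\in\cS_j}\cP_\vc(\hy_s;\beta_s\Lambda_s^{-1};u,k).
\end{equation}
Here $\hy_s=\sy_s$ for free $s$ and $\sx_{J+1}=\sa_{J+1}$. For $j\le J$ we set, at each position,
\[
\sz_j=\sy_{jM},\qquad \sx_j=\sx_\Gamma(\sa_j,\sz_j),\qquad \se_j=\se_\Gamma(\sa_j,\sz_j),\qquad \hy_{jM}=\sz_j\cc\se_j .
\]
All these operations preserve $\preceq$ and are weakly continuous. The iterates started from $\sx_j=\hy_s=\Delta_0$ are therefore monotone and converge weakly to a solution, which we call \emph{the fixed point}. Replacing $J$ by a smaller value, with $k$ and $\Gamma$ unchanged, amounts to forcing the messages of the last levels to be $\Delta_0$. Hence the fixed point is upgraded when $J$ increases.

Write $G_j=G(\sa_j,\sz_j)$. By \eqref{eq:dual}, the information that a message $\sy$ adds to a bit with density $\sx$ is
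\[
D(\sx,\sy)=H(\sx)-H(\sx\vc\sy)=H(\sx\cc\sy)-H(\sy)\in[0,1].
\]

\begin{definition}
For $1\le j\le J$, the \emph{excess} and the \emph{flux} of class $j$ are the functions of position
\[
E_j=G_j+\alpha_j\sum_{s\in\cS_j^\circ}I(\sy_s)+\gamma I(\sz_j)-h,\qquad
F_j=\frac{\gamma}{\Lambda_{jM}}D(\sx_{j+1},\hy_{jM}).
\]
We also set $E_{J+1}=H(\sx_{J+1})-h$ and $F_0=F_{J+1}=0$.
\end{definition}

\begin{proposition}\label{prop:cons}
At the fixed point, $E_j'=2F_{j-1}-F_j$ for $1\le j\le J+1$. Moreover, for all $s$ and all $1\le j\le J$,
\begin{equation}\label{eq:flux}
0\le H(\sy_s)'\le 1/\Lambda_s,\qquad 0\le F_j\le\gamma H(\sz_j)' .
\end{equation}
\end{proposition}
\begin{IEEEproof}
The Poisson processes in \eqref{eq:DE} at positions $u$ and $u+\dd u$ differ with probability $O(\dd u)$, and by more than one point with probability $O(\dd u^2)$. So $\sa_j$ and $\sy_s$ are Lipschitz in total variation. The cell quantities are multilinear in the $b+\gamma b$ individual channels, so they are Lipschitz too. We may thus compute derivatives by adding one Poisson point to one channel at a time. This gives
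\begin{equation}\label{eq:Hy}
H(\sy_s)'=D(\sx_{j(s)},\sy_s)/\Lambda_s .
\end{equation}
Since $\hy_{jM}\preceq\sz_j$, we have $D(\sx_{j+1},\hy_{jM})\le D(\sx_{j+1},\sz_j)$, and \eqref{eq:flux} follows.

Next we differentiate $G_j$. When the position decreases, each bit gains an observation $\hy_s$ at rate $\beta_s/\Lambda_s$. The entropy of $U$ drops by the information gained about that bit, which is $D(\sx_j,\hy_s)$ on average over the bits.

When the position increases, the channel of each parity changes from $\sz_j$ to $\sz_j\cc\sx_{j+1}$ at rate $1/\Lambda_{jM}$. The entropy of $U$ is the entropy of this parity plus the entropy of $U$ given the parity, and the second term does not change. On average over the parities, the first term increases by
\begin{align*}
H(\se_j\vc(\sz_j\cc\sx_{j+1}))-H(\se_j\vc\sz_j)
&=\big[H(\sz_j\cc\sx_{j+1})-H(\sz_j)\big]-\big[H(\hy_{jM}\cc\sx_{j+1})-H(\hy_{jM})\big]\\
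&=D(\sx_{j+1},\sz_j)-D(\sx_{j+1},\hy_{jM}),
\end{align*}
where we used \eqref{eq:dual} twice. Therefore
\[
G_j'=\sum_{s\in\cS_j}\frac{\beta_s}{\Lambda_s}D(\sx_j,\hy_s)+\gamma H(\sz_j)'-F_j .
\]
By \eqref{eq:Hy}, a free level contributes $\alpha_jH(\sy_s)'$ to the sum. The level $(j-1)M$ contributes $2F_{j-1}$. This proves the claim for $j\le J$. For $j=J+1$ only the contribution $2F_J$ is present.
\end{IEEEproof}

For $0\le j\le J$ put $T_j=\sum_{i=1}^j2^{j-i}E_i$, so that $T_0=0$ and $T_j=E_j+2T_{j-1}$.

\begin{lemma}\label{lem:T}
For $1\le j\le J+1$ we have $0\le E_j(k)\le2\max_sQ(\sy_s(k))$. For $1\le j\le J$ we have $T_j'=-F_j\le0$, $T_j\ge0$, and
\begin{equation}\label{eq:T0}
2T_{j-1}(0)=h-m\alpha_j-\eta+\sum_{i<j}2^{j-i}G_i(0).
\end{equation}
\end{lemma}
\begin{IEEEproof}
At position $k$ we have $\sa_j=\ch$. Thus $E_{J+1}(k)=0$, and $h-\gamma I(\sz_j(k))\le G_j(k)\le h$ for $j\le J$. This gives the first claim. The identity $T_j'=-F_j$ follows from Proposition~\ref{prop:cons} by induction, and then $T_j\ge T_j(k)\ge0$.

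At position $0$ all $\sy_s$ equal $\Delta_\infty$. By \eqref{eq:alpha}, $E_1(0)=G_1(0)+\gamma-\eta$, and $E_j(0)=G_j(0)-(\gamma-\eta)$ for $j\ge2$. Hence $T_j(0)=\gamma-\eta+\sum_{i\le j}2^{j-i}G_i(0)$ for $j\ge1$. This gives \eqref{eq:T0} for $j\ge2$. For $j=1$ both sides vanish.
\end{IEEEproof}

\section{Shape of the Fixed Point}\label{sec:shape}

We now show that each level becomes useless exponentially fast on its own scale, and that a cell has good inputs wherever its checks are informative.

\begin{proposition}\label{prop:shape}
The fixed point satisfies
\begin{align}
Q(\sy_s(p))&\le2e^{-\kappa_sp/\Lambda_s}&&\text{for all $s$ and all }p\in[0,k],\label{eq:decay}\\
B(\sa_j(u))&\le\sigma&&\text{for all $j\le J$ and all }u\le\sqrt R\,\Lambda_{jM}.\label{eq:good}
\end{align}
\end{proposition}
\begin{IEEEproof}
We keep $k$ and $\Gamma$ fixed and use induction on the number of classes. In this proof $J$ may be any integer with $1\le J\le k/K$. By the induction hypothesis and monotonicity in $J$, we have $B(\sa_i(0))\le\sigma$ for $i<J$; for $J=1$ this is vacuous. Since $\sz_i(0)=\Delta_\infty$, Lemma~\ref{lem:cell}, \eqref{eq:G} and \eqref{eq:order} give $G_i(0)\le2^{-2^g}\le2^{-k}$ for $i<J$. For $j\le J$, the sum in \eqref{eq:T0} is therefore at most $2^{J-k}\le2^{1-K}\le\omega^Me^{-\lambda K}\le\eta/4$.

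\emph{Lower bounds on the entropy.} Let $j\le J$. By Lemma~\ref{lem:T} and \eqref{eq:G},
\[
0\le T_j(u)\le E_j(u)+2T_{j-1}(0)\le H(\sx_j(u))+\gamma I(\sz_j(u))-\tfrac34\eta ,
\]
so that
\begin{equation}\label{eq:L1}
H(\sx_j(u))\ge\tfrac34\eta-Q(\sy_{jM}(u)).
\end{equation}
By Proposition~\ref{prop:cons} we also have $E_{j+1}(u)\ge E_{j+1}(k)-2\int_u^kF_j\ge-2\gamma$. With \eqref{eq:G} this gives
\begin{equation}\label{eq:L2}
H(\sx_{j+1}(u))\ge h-3\gamma-\max_{s\in\cS^\circ_{j+1}}Q(\sy_s(u)),
\end{equation}
where an empty maximum is zero.

\emph{Proof of \eqref{eq:decay}.} We use downward induction on $s$. Let $u\ge\Lambda_s$. Every level $s'>s$ has $Q(\sy_{s'}(u))\le2e^{-\kappa R}\le\eta/4$. If $s$ is free, \eqref{eq:L1} gives $H(\sx_{j(s)}(u))\ge\eta/2$. If $s=jM$, \eqref{eq:L2} gives $H(\sx_{j(s)}(u))\ge h_0/2$. In both cases $1-Q(\sx_{j(s)}(u))\ge\kappa_s$, by \eqref{eq:order}. Since $Q$ is multiplicative,
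\[
Q(\sy_s(p))=\exp\Big(-\int_0^p\frac{\dd u}{\Lambda_s}\big(1-Q(\sx_{j(s)}(u))\big)\Big)\le e^{\kappa_s}e^{-\kappa_sp/\Lambda_s}\le 2e^{-\kappa_sp/\Lambda_s}.
\]

\emph{Proof of \eqref{eq:good}.} The density $\sa_j(u)$ degrades as $u$ increases, so it is enough to take $u=\sqrt R\,\Lambda_{jM}$. By Lemma~\ref{lem:T}, \eqref{eq:flux}, \eqref{eq:decay} and $k\ge J$,
\[
T_j(u)\le T_j(k)+\gamma I(\sz_j(u))\le2^{J+2}e^{-\kappa Rk}+2e^{-\kappa\sqrt R}\le8e^{-\kappa R}+2e^{-\kappa\sqrt R}.
\]
On the other hand, $u/\Lambda_s\le R^{-1/2}$ for all $s<jM$. So \eqref{eq:flux} gives $I(\sy_s(u))\ge1-R^{-1/2}$ for $s\in\cS_j^\circ$, and $2T_{j-1}(u)\ge2T_{j-1}(0)-R^{-1/2}$. With \eqref{eq:G} and \eqref{eq:T0} we obtain
\[
T_j(u)\ge\big[H(\sa_j(u))+m\alpha_j-R^{-1/2}-h\big]+\big[h-m\alpha_j-\eta-R^{-1/2}\big].
\]
Comparing the two bounds and using \eqref{eq:RK}, we find $H(\sa_j(u))\le2\eta$. Hence $B(\sa_j(u))\le\sqrt{2\eta}=\sigma$.
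\end{IEEEproof}

\section{Convergence in Logarithmic Time}\label{sec:conv}

We turn to the DE of the actual decoder. Capital letters denote densities of messages computed within time $t\in[0,k]$. As in \eqref{eq:DE}, let
\[
\sY^t_s(p)=\cP_\cc(\sX^t_{j(s)};\Lambda_s^{-1};0,p),\qquad
\sA^t_j(u)=\ch\vc\mathop{\vc}_{s\in\cS_j}\cP_\vc(\hY^t_s;\beta_s\Lambda_s^{-1};u,k).
\]
A bit sends $\sX$ along a coupling edge and $\sV$ inside its cell:
\[
\sX_j^t=\sA_j^t\vc(\sW_j^t)^{\vc3},\qquad \sV_j^t=\sA_j^t\vc(\sW_j^t)^{\vc2}\quad(j\le J),\qquad \sX^t_{J+1}=\sA^t_{J+1}.
\]
A check of level $s$ at position $p$ sends $\hY$ along a coupling edge and $\sW$ inside its cell. Put $t'=t-\tau_s(p)$. If $t'<0$ these messages are $\Delta_0$. Otherwise, at position $p$,
\[
\hY_s^t=\sY_s^{t'}\quad(s\text{ free}),\qquad
\hY_{jM}^t=\sY_{jM}^{t'}\cc(\sV_j^{t'})^{\cc r},\qquad
\sW_j^t=\sY_{jM}^{t'}\cc(\sV_j^{t'})^{\cc(r-1)}.
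\]
Since $t'\le t-1$, this defines all densities by induction on $\lfloor t\rfloor$.

\begin{proposition}\label{prop:conv}
For every $j\le J$ we have $B(\sA_j^k(0))\le2\sigma$.
\end{proposition}

To compare BP with exact inference in a cell, we use messages started from perfect knowledge. At each position let
\[
\sv_j^0=\Delta_\infty,\qquad \sw_j^\ell=\sz_j\cc(\sv_j^{\ell-1})^{\cc(r-1)},\qquad \sv_j^\ell=\sa_j\vc(\sw_j^\ell)^{\vc2}\qquad(\ell\ge1).
\]

\begin{lemma}\label{lem:sandwich}
For $t\le k$ and $\ell\ge1$, the densities $\hY^t_s,\sW^t_j,\sA^t_j,\sV^t_j,\sX^t_j,\sY^t_s$ are degraded with respect to $\hy_s,\sw^\ell_j,\sa_j,\sv^\ell_j,\sx_j,\sy_s$, respectively. Moreover, for $j\le J$,
\begin{equation}\label{eq:wired}
\sx_j\preceq\sa_j\vc(\sw_j^g)^{\vc3},\qquad \hy_{jM}\preceq\sz_j\cc(\sv_j^g)^{\cc r}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
We use induction on $\lfloor t\rfloor$ and treat the six densities in the order listed. Only $\hY^t_{jM}$ and $\sX_j^t$ need more than monotonicity. Unfolding the recursion for $\sX_j^t$ inside the cell gives a regular tree with at most $k<g$ layers of checks. By the girth assumption, it is a subgraph of $\Gamma$ around any bit. Its bits and parities are observed through channels that are degraded with respect to $\sa_j$ and $\sz_j$. Exact inference in $\Gamma$ uses at least these observations, so $\sX_j^t\preceq\sx_j$. The same argument around a check gives $(\sV_j^{t'})^{\cc r}\preceq\se_j$.

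For \eqref{eq:wired}, reveal all bits of $\Gamma$ at distance at least $2g$ from the given bit, or at least $2g+1$ from the given check. What remains is a tree with known leaves, and inference on it gives the densities on the right.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:conv}]
Let $\theta_s(p)=e^{-\kappa_sp/(2\Lambda_s)}$, so that $Q(\sy_s)\le2\theta_s^2$. We claim that, for all $t\le k$, all integers $\ell>t$ and all positions,
\begin{equation}\label{eq:claim}
d(\hY_s^t,\hy_s)\le\omega^se^{-\lambda t}\theta_s,\qquad
d(\sW_j^t,\sw_j^\ell)\le\omega^{jM}e^{-\lambda t}\theta_{jM}.
\end{equation}

We first record what \eqref{eq:claim} implies at the same time $t$. Replacing the factors of $\sA_j^t$ one by one and using \eqref{eq:mult}, we get
\begin{equation}\label{eq:dA}
d(\sA_j^t,\sa_j)(u)\le\sum_{s\in\cS_j}\beta_s\int_u^k\frac{\dd p}{\Lambda_s}\,d(\hY^t_s,\hy_s)(p)
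\le e^{-\lambda t}\sum_{s\in\cS_j}\frac{2\beta_s}{\kappa_s}\omega^s\theta_s(u).
\end{equation}
Note that $2\beta_s/\kappa_s\le1$. For $j\le J$, \eqref{eq:wired} and \eqref{eq:mult} give
\begin{align}
d(\sX_j^t,\sx_j)&\le d(\sA_j^t,\sa_j)+3\omega^{jM}e^{-\lambda t}\theta_{jM},\label{eq:dX}\\
d(\sV_j^t,\sv_j^\ell)&\le d(\sA_j^t,\sa_j)+2B(\sa_j)\,\omega^{jM}e^{-\lambda t}\theta_{jM}
\le\omega^{jM}e^{-\lambda t}\Big(\frac1{\omega-1}+2\sigma\Big)\le\frac{\omega^{jM}e^{-\lambda t}}{6r}.\label{eq:dV}
\end{align}
In \eqref{eq:dV} we used that all levels of $\cS_j$ are below $jM$, and that $B(\sa_j)\theta_{jM}\le\sigma$ everywhere. The latter follows from \eqref{eq:good} up to position $\sqrt R\Lambda_{jM}$, and from \eqref{eq:RK} beyond it.

We prove \eqref{eq:claim} by induction on $\lfloor t\rfloor$. Fix $s$ and $p$, and put $\xi=p/\Lambda_s$ and $t'=t-1-\xi$. Since $\kappa_s\ge4\lambda$ and $2e^\lambda\le3$, \eqref{eq:decay} gives
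\begin{equation}\label{eq:pay}
Q(\sy_s(p))\,e^{-\lambda t'}\le3e^{-\lambda\xi}e^{-\lambda t}\theta_s(p).
\end{equation}
Suppose that $t'<0$, as is always the case for $t<1$. The messages of the check are then $\Delta_0$. Since $1-B\le Q$, the left sides of \eqref{eq:claim} are at most $Q(\sy_s(p))$. The claim follows from \eqref{eq:pay} and $\omega\ge3$.

Suppose now that $t'\ge0$, so that \eqref{eq:dA}--\eqref{eq:dV} hold at time $t'$. Replace the factors of $\sY_s^{t'}(p)$ one by one and apply Lemma~\ref{lem:contract}, bounding $Q$ of the other factors by its value at the fixed point. Seen from one of its points, the rest of a Poisson process is the same Poisson process. Therefore
\[
d(\sY_s^{t'},\sy_s)(p)\le Q(\sy_s(p))\int_0^p\frac{\dd u}{\Lambda_s}\,d(\sX^{t'}_{j(s)},\sx_{j(s)})(u).
\]
By \eqref{eq:dA} and \eqref{eq:dX}, the integrand is at most a sum of multiples of $e^{-\lambda t'}\omega^{s'}\theta_{s'}(u)$ over levels $s'\le s+M$. After division by $\omega^se^{-\lambda t'}$, their contributions to the integral are as follows.
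\begin{itemize}
\item The levels $s'<s$ give at most $\xi/(\omega-1)=\lambda\xi/18$.
\item The level $s$ gives at most $4\beta_s/\kappa_s^2\le1/18$, by \eqref{eq:load}.
\item There are at most $M$ levels $s'>s$. Each has coefficient at most $3$ and $\int_0^\infty\theta_{s'}\le2\Lambda_s/(\kappa R)$. Together they give at most $6M\omega^M/(\kappa R)\le1/18$.
\end{itemize}
With \eqref{eq:pay} this yields
\begin{equation}\label{eq:half}
d(\sY_s^{t'},\sy_s)(p)\le\frac{3(\lambda\xi+2)e^{-\lambda\xi}}{18}\,\omega^se^{-\lambda t}\theta_s(p)\le\tfrac12\,\omega^se^{-\lambda t}\theta_s(p),
\end{equation}
which proves the claim for free $s$.

If $s=jM$, we must also replace at most $r$ factors $\sV_j^{t'}$. For $\hY^t_s$ we replace them by $\sv_j^g$ and use \eqref{eq:wired}. For $\sW_j^t$ we replace them by $\sv_j^{\ell-1}$. Both $g$ and $\ell-1$ exceed $t'$. By Lemma~\ref{lem:contract}, \eqref{eq:dV} and \eqref{eq:pay}, this adds at most
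\[
r\,Q(\sy_s(p))\,\frac{\omega^se^{-\lambda t'}}{6r}\le\tfrac12\,\omega^se^{-\lambda t}\theta_s(p)
\]
to \eqref{eq:half}, and \eqref{eq:claim} is proved.

Finally, \eqref{eq:good}, \eqref{eq:dA} and \eqref{eq:RK} give $B(\sA_j^k(0))\le\sigma+\omega^{JM}e^{-\lambda KJ}\le2\sigma$.
\end{IEEEproof}

\section{Codes of Finite Length}\label{sec:finite}

It remains to show that most of the trees $\cT_i$ fit into a graph of polynomial size. We use the Mecke formula \cite[Thm.~4.4]{LP}: for a Poisson process $\Pi$ of intensity $\nu$ and $f\ge0$,
\[
\mathbb E\sum_{x_1,\dots,x_q\in\Pi\ \text{distinct}}f(x_1,\dots,x_q;\Pi)=\int\dd\nu^q\;\mathbb Ef(x_1,\dots,x_q;\Pi\cup\{x_1,\dots,x_q\}).
\]
In particular, a sum over cells can be evaluated by inserting a root at a given position.

Fix a root of class $j\le J$ in $[0,L]$. A unit is \emph{explored} if it contains a node of some $\cT_i$. Reveal all coupling edges that join an explored unit to a unit that is not to the left of the root. This gives a connected graph $\cU$ on units, marked with their types, their positions and the endpoints of the edges. It determines the trees $\cT_i$. Let $\mathbb P$ be its law.

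Let $\mathbb P^*$ be the law obtained when each explored unit instead receives an independent Poisson family of \emph{new} neighbors, with the same intensities. A check of delay at most $k$ has position $p<k\Lambda_s$. So neither the finite range of the coupling edges nor the end of the interval $[0,L+k]$ affects the trees. Also, $\Gamma$ has girth greater than $4k$. It follows that under $\mathbb P^*$ the $\cT_i$ are independent, and the LLR computed on each has density $\sA_j^k(0)$.

\begin{lemma}\label{lem:size}
There is $Z=\eps^{-O(1)}$ such that $\mathbb E^*|\cT_i|\le Z$ for every root and every $i$.
\end{lemma}
\begin{IEEEproof}
The children of a bit are at most three checks of its cell, and coupled checks whose delays have intensity at most $2$ on $[1,\infty)$. A check of delay $\tau$ has on average at most $r+\tau$ children. Choose a constant $K_2$ such that
\[
3\sup_{\tau\ge1}(r+\tau)e^{-K_2\tau}+2\int_1^\infty\dd\tau\,(r+\tau)e^{-K_2\tau}\le\tfrac12 .
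\]
Give weight $e^{-K_2t}$ to a bit reached with total delay $t$. The expected weight of each generation is at most half that of the previous one. Hence $\cT_i$ has on average at most $2e^{K_2k}$ bits. Each bit has on average at most $3+2k$ children, so we can take $Z=2(4+2k)e^{K_2k}$.
\end{IEEEproof}

Under $\mathbb P^*$ each explored unit has on average at most $3bk$ new neighbors. Thus $\mathbb E^*|\cU|\le1+3bk\cdot bZ\le4b^2kZ$. Put $S=4b^2kZ/\eps$. We have $3bkS^2\bar\varphi\le b^7\eps^{-O(1)}/N$ and $b\le N^{1/8}$. For $N\ge\eps^{-\mu}$ with $\mu$ large, it follows that
\begin{equation}\label{eq:sparse}
3bkS^2\bar\varphi\le\eps .
\end{equation}

\begin{lemma}\label{lem:compare}
On the event that $\cU$ is a tree with at most $S$ units, $1-\eps\le\dd\mathbb P/\dd\mathbb P^*\le2$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:compare}.
\end{IEEEproof}

\begin{definition}
The root is \emph{good} if $\cU$ is a tree with at most $S$ units and $\sum_i|\cT_i|\le bZ/\eps$.
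\end{definition}

By Markov's inequality and Lemma~\ref{lem:compare}, the root is good with probability at least $1-3\eps$. In that case every cycle among the explored nodes lies inside a cell and has length greater than $4k$. So the $\cT_i$ are disjoint subtrees of the Tanner graph, and $\cT_i$ meets the root only in $i$.

The last lemma lets one code serve all channels.

\begin{lemma}\label{lem:net}
There is a set $\mathcal N$ of at most $\exp(\eps^{-2})$ BMS channels of entropy $h$ such that every BMS channel of capacity at least $C$ can be degraded to a member of $\mathcal N$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:basic}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Draw the multiscale graph. Call a bit a \emph{candidate} if it has class at most $J$ and position in $[0,L]$. We keep a candidate if its cell is good and if neither it nor any adjacent check has more than $10k$ coupling edges. We shorten all other bits and delete empty checks. All remaining degrees are at most $r+10k=O(\log(1/\eps))$.

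\emph{Rate.} The mean number of candidates is $nL(1-2^{-J})$, which lies in $[(1-2\eps)N,(1-\eps)N]$. By \eqref{eq:alpha}, the mean number of checks is
\[
n(L+k)\sum_{j\le J}2^{-j}(m\alpha_j+\gamma)=(1-\eps^2)N\big[h(1-2^{-J})+(\gamma-\eta)2^{-J}\big]\le hN .
\]
Both numbers have variance at most $bN$. For $\mu$ large, with probability at least $0.9$, both are within $\eps N$ of their means.

The number of coupling edges of a bit is Poisson with mean at most $2k$. So is the number of further coupling edges of an adjacent check. Such a variable reaches $10k$ with probability at most $e^{-6k}$. Hence a candidate fails the degree condition with probability at most $(4+2k)e^{-6k}\le\eps$. The mean number of shortened candidates is thus at most $4\eps N$, and with probability at least $0.9$ there are at most $40\eps N$ of them.

On these two events, at most $N$ bits are kept, and they outnumber the checks by at least $(1-43\eps-h-\eps)N=(C-45\eps)N$. We bring the length to exactly $N$ by adding bits that are forced to zero by checks of weight one.

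\emph{Error probability.} Let $i$ be a candidate in a good cell. Take the ball of radius $2g$ around $i$ in its cell, and attach $\cT_{i'}$ to each bit $i'$ of this ball. The result is a subtree of the Tanner graph, and it is the computation tree of the decision on $i$. Let $B_i(\ch)$ be the Bhattacharyya parameter of its output when all its bits are sent through $\ch$ and all earlier decisions are correct. For $\ch\in\mathcal N$, Proposition~\ref{prop:conv} and Lemma~\ref{lem:cell} give $\mathbb E^*B_i(\ch)\le2^{-2^g}$. By Lemma~\ref{lem:compare} and Markov's inequality, with probability at least $0.9$,
\begin{equation}\label{eq:union}
\sum_{\ch\in\mathcal N}\sum_iB_i(\ch)\le20\exp(\eps^{-2})\,N\,2^{-2^g}.
\end{equation}
Let $\delta=1/(16\log_2K_1)$. Then $2^g\ge N^{2\delta}/2$, so the right side is at most $\exp(-N^\delta)$ when $N\ge\eps^{-\mu}$ and $\mu$ is large.

Fix a graph for which the three events hold, and a channel of capacity at least $C$. Let $\ch\in\mathcal N$ be degraded with respect to this channel. By symmetry we may assume that the zero word is sent, counting ties as errors. A block error implies that some decision is wrong when the earlier bits are supplied correctly. On a tree, sum-product computes the exact posterior. Upgrading the channel and shortening bits can therefore only decrease the Bhattacharyya parameter of its output. So the decision on $i$ is wrong with probability at most $B_i(\ch)$, and \eqref{eq:union} bounds the block error probability.

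\emph{Complexity.} A good cell costs $O(bZ/\eps+bg)$ operations, and the other cells need no decoding. Substituting the decisions costs $O(k)$ per bit. The total is $O(N(\eps^{-O(1)}+\log N))$.

To finish, we replace $\eps$ by $\eps/45$ and enlarge $\mu$. If the original $\eps$ is at least $C$, the zero code suffices.
\end{IEEEproof}

\section{Illustrations}\label{sec:ill}

\subsection{A Fixed Channel}

Take any BMS channel with capacity in $(0,1)$, for instance a BSC or a binary-input Gaussian channel. Fix $\rho\in(0,1]$ and put $\eps=N^{-\rho/\mu}$. For all large $N$, Theorem~\ref{thm:main} gives a code with row and column weights $O(\log N)$, gap to capacity at most $N^{-\rho/\mu}$, and block error probability at most $\exp(-N^\delta)$. It is decoded in $O(N^{1+\rho})$ operations.

\subsection{Compression by Sparse Matrices}

The matrix constructed above has at most $(1-C+\eps)N$ rows. The decoder works in any coset if we flip the signs of the checks according to the syndrome. Applying this to the BSC shows that a biased binary memoryless source can be compressed to within $\eps$ of its entropy at length $\eps^{-O(1)}$. Each compressed bit depends on $O(\log(1/\eps))$ source bits, and each source bit affects $O(\log(1/\eps))$ compressed bits.

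\section{Conclusion}

Three questions are left open. The first is the size of the exponent. We have not optimized $\mu$, and our bound deteriorates as $C\to1$, so it is natural to ask for a small exponent independent of $C$. The second is whether the restarts and the hard decisions can be removed from the decoder. The third is the predicted exponent $3$ for the regular coupled ensemble. There the front is close to critical, and a proof seems to require control of BP on computation graphs with many cycles.

\appendix

\subsection{Basic Bounds}\label{app:basic}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:contract}]
Both sides are linear in $\sy$, so we may take $\sy$ to be a BSC, with $Q(\sy)=q$. Let $\zeta$ be the conditional mean of a uniform $\pm1$ input given the output of $\sa$. Then $B(\sa)=\mathbb E\sqrt{1-\zeta^2}$ and $B(\sa\cc\sy)=\mathbb E\sqrt{1-q\zeta^2}$. The function $f(\zeta)=\sqrt{1-q\zeta^2}-q\sqrt{1-\zeta^2}$ is convex on $[-1,1]$, because
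\[
f''(\zeta)=q\big[(1-\zeta^2)^{-3/2}-(1-q\zeta^2)^{-3/2}\big]\ge0 .
\]
The corresponding variable $\zeta'$ for $\sa'$ is a conditional expectation of $\zeta$. Jensen's inequality gives $\mathbb Ef(\zeta')\le\mathbb Ef(\zeta)$, which is the claim.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:net}]
Let $q=\lceil2/\eps\rceil$ and write the channel as a mixture of BSCs. Round the entropy of each BSC up to a multiple of $1/q$. Round the weights of the $q$ entropies below $1$ down to multiples of $1/q^2$, and give the remaining weight to $\Delta_0$. Both steps are degradations, and each adds at most $1/q$ to the entropy. The entropy is now at most $h$, and we add erasures until it equals $h$. There are at most $(q^2+1)^q$ outcomes, which is less than $\exp(\eps^{-2})$ for $\eps\le1/90$.
\end{IEEEproof}

\subsection{Comparison with the Branching Process}\label{app:compare}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:compare}]
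Let $\nu$ be the intensity measure of the units to the right of the root, on the space of types and positions. Let $\varphi(x,y)\le\bar\varphi$ be the probability of an edge between units $x$ and $y$. Then $\int\dd\nu(y)\,\varphi(x,y)\le3bk$.

Consider a tree outcome with at most $S$ units, and let $\mathcal E$ be its set of explored units. The endpoints of the edges are uniform under both laws. Apart from this common factor, the density of the outcome under $\mathbb P^*$, with respect to a product of copies of $\nu$, is
\[
\prod_{\text{edges}}\varphi\;\cdot\;\exp\Big(-\int\dd\nu(y)\sum_{x\in\mathcal E}\varphi(x,y)\Big).
\]
Under $\mathbb P$, the outcome occurs exactly when its edges are present, its other pairs that meet $\mathcal E$ are not joined, and no further unit is joined to $\mathcal E$. By the Mecke formula its density is
\[
\prod_{\text{edges}}\varphi\;\cdot\prod_{\text{non-edges meeting }\mathcal E}(1-\varphi)\;\cdot\;\exp\Big(-\int\dd\nu(y)\Big[1-\prod_{x\in\mathcal E}(1-\varphi(x,y))\Big]\Big).
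\]
The middle product lies between $1-S^2\bar\varphi$ and $1$. By inclusion--exclusion, the first integrand minus the second lies between $0$ and $\sum_{x\ne x'}\varphi(x,y)\varphi(x',y)$. The integral of this sum is at most $3bkS^2\bar\varphi$. By \eqref{eq:sparse}, the ratio of the densities lies in $[1-\eps,e^\eps]$.
\end{IEEEproof}

\end{document}
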